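# A mixing flow on a Fermi surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the semiclassical motion of an electron in a constant magnetic field can be mixing on an entire Fermi surface whose fixed points are all non-degenerate. This happens for an explicit dispersion law on the surface $\cos x+\cos y+\cos z=0$, and for an open dense set of even analytic laws near the tight-binding law.

## 1. Introduction

**Motivation and main results.** An electron in a metal, subject to a constant magnetic field $B$, moves on the torus of quasi-momenta $\mathbb T^3=\mathbb R^3/(2\pi\mathbb Z)^3$ according to
$$\dot p=\nabla\varepsilon(p)\times B. \tag{1.1}$$
The dispersion law $\varepsilon$ is an even function on $\mathbb T^3$. The flow preserves each Fermi surface $\Sigma=\{\varepsilon=E\}$ and the area $dS/|\nabla\varepsilon|$ on it. Its trajectories are the sections of $\Sigma$ by planes perpendicular to $B$.

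Novikov posed the problem of describing these trajectories in 1982 [Nov]. Typically the open ones stay at bounded distance from straight lines [Zor, D1]. However, Tsarev and Dynnikov found exceptional *chaotic* regimes, in which a trajectory can fill a surface of genus three or more; see the survey [DMN]. The word refers to the geometry of the trajectories, and leaves open a basic statistical question.

*Can the flow on a Fermi surface be mixing, if all its fixed points are non-degenerate?*

For general area-preserving flows this question goes back to Katok, Sinai and Stepin [KSS]. Ulcigrai proved that the answer is almost always no [U2], and Chaika and Wright constructed an exception in genus five [CW]. Neither result reaches Novikov's problem. The flows (1.1) form a family of measure zero, and on a given Fermi surface with a given velocity only the direction of $B$ can be adjusted. To our knowledge, the strongest mixing property known in the chaotic regimes is weak mixing, which follows from a recent theorem of Kanigowski, Okunev and Zelada [KOZ]. We show that the answer is yes.

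**Theorem 1.1.** *Let $\varepsilon=(2+\cos y)(\cos x+\cos y+\cos z)$, and let $\Sigma$ be the genus three surface $\{\varepsilon=0\}$. There is a Cantor set of directions $B$ for which*

$(\ast)$ *the flow (1.1) on $\Sigma$ has exactly four fixed points, all non-degenerate saddles, has no saddle connections, and is mixing; and the coordinates of $B$ are rationally independent.*

A saddle connection is a trajectory from a saddle to a saddle, possibly the same one. Since there are none, every non-constant trajectory is dense in $\Sigma$ (see [KOZ, Section 3]), so these regimes are chaotic. Since $\nabla\varepsilon$ is odd, mixing implies that the velocity autocorrelation of the electron tends to zero.

If the energy may be adjusted too, the phenomenon is robust.

**Theorem 1.2.** *In the space of even real-analytic functions on $\mathbb T^3$ with the $C^3$ topology, the tight-binding law $\cos x+\cos y+\cos z$ has a neighbourhood with an open dense subset on which the following holds. There is a Cantor set of directions $B$, and for each an energy $E$, such that $\{\varepsilon=E\}$ is a connected surface of genus three and $(\ast)$ holds.*

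**Shearing by reflection.** Orbits that pass near a saddle are delayed, and unequal delays shear transverse arcs in the direction of the flow. Kochergin showed how to deduce mixing from such shearing together with ergodicity [Koc]. The difficulty is that passages on opposite sides of a saddle have opposite effects. We avoid this cancellation with the technique of [CW]: the flow is a limit of non-minimal flows whose components see the saddles asymmetrically. In [CW] these are built from skew products of the type studied by Veech [Vee]. Here they must be found among the flows (1.1).

Our approximations are completely periodic, and we call them *edge regimes*. An edge regime has four cylinders of closed orbits, separated by two graphs of saddle connections. After a suitable perturbation of size $d$, orbits drift slowly across the cylinders, and the two graphs act as mirrors. A bouncing orbit always meets one graph from above and the other from below. The two kinds of reflection contribute shears of about
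$$-\frac{4c_1}{d}\log\frac1d\qquad\text{and}\qquad \frac{4c_2}{d}\log\frac1d ,$$
where $1/c_i$ is the positive eigenvalue of the saddles on the $i$-th graph. For generic $c_1/c_2$ these do not cancel. For a sequence of values of $d$ the perturbed flow is again an edge regime, so the step can be repeated. This gives the following criterion, whose terms are defined in Sections 2 and 3.

**Theorem 1.3.** *Suppose that an even real-analytic law has an admissible edge regime $P$. Then every neighbourhood of $P$ contains a Cantor set of regimes $(B,E)$, with distinct directions $B$, that satisfy $(\ast)$.*

**Open problems.** Our directions are produced by a Liouville construction, and we obtain no rate of mixing.

**Problem 1.4.** In Theorem 1.1, are the mixing directions dense among the chaotic directions?

**Problem 1.5.** Does a generic law that has chaotic regimes always have one that is mixing on a chaotic component?

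**Related work.** When closed trajectories bound traps, the flow is not ergodic, but for typical area-preserving flows of this kind each minimal component is mixing. This was conjectured by Arnold on the torus [Arn] and proved in increasing generality in [SK, U1, Rav]; an exception appears in [FKZ]. For diffusion and unique ergodicity in chaotic regimes, see [AHS, DHS].

Edge regimes are modelled on the periodic boundary points of Dynnikov's stability zones. The fact that new zones are attached at such points is part of his theory [D2, DMN]; we prove the version we need directly. Testing mixing on derivatives along the flow, by an integration by parts, is a device used by Forni and Ulcigrai [FU].

**Plan of the paper.** Section 2 collects estimates near a saddle. Section 3 defines edge regimes and lists our assumptions, and Section 4 constructs new edge regimes from old ones. Section 5 contains the shearing estimate and Section 6 the estimate that gives ergodicity. We prove Theorem 1.3 in Section 7, and deduce Theorems 1.1 and 1.2 in Section 8.

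## 2. Saddles and shear

**Regimes.** Let $\Lambda=(2\pi\mathbb Z)^3$, and fix an even real-analytic law $\varepsilon$. A *regime* is a pair $P=(B,E)$, where $E$ is a regular value of $\varepsilon$ and $B=(B_1,B_2,1)$. This normalization of $B$ only rescales time, after a permutation of the axes if necessary.

Let $X$ be the vector field (1.1) on $\Sigma$ and $\phi_t$ its flow. Let $\eta$ be the restriction of $B\cdot dp$ to $\Sigma$, with multivalued primitive $H=B\cdot p$. Orient $\Sigma$ so that the area form $\omega=dS/|\nabla\varepsilon|$ satisfies $i_X\omega=\eta$, and let $\mu$ be the normalized area. The words *up* and *down* refer to $H$.

A closed curve has a *class* in $\Lambda$, and the integral of $\eta$ along it is the scalar product of $B$ with its class. The involution $\iota(p)=-p$ commutes with the flow, preserves $\mu$ and reverses $\eta$.

Suppose that the zeros of $X$ are non-degenerate saddles. The *weight* of a saddle with eigenvalues $\pm\lambda$ is $c=1/\lambda$. For regimes $Q$ near $P$, we identify the surfaces by diffeomorphisms depending smoothly on $Q$. By the Morse lemma with parameters, we may arrange that the saddles do not move, and that near each saddle $s$
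$$H-H(s)=\xi\zeta$$
in a fixed coordinate box $|\xi|,|\zeta|\le r$. An orbit *passes $s$ at level $u$* if $H-H(s)=u$ along it near $s$.

**The shear.** Fix a metric that is Euclidean in the boxes. Away from the saddles, put
$$Y=\frac{\nabla H}{|\nabla H|^2},\qquad \psi=\operatorname{div}_\omega Y,\qquad S_t=\int_0^t\psi\circ\phi_s\,ds,$$
with gradients taken on $\Sigma$ in this metric. Thus $\eta(Y)=1$.

**Lemma 2.1.** *The following hold away from the saddles.*

1. *$Y(f\circ\phi_t)=(Yf)\circ\phi_t-S_t\cdot(Xf)\circ\phi_t$ for every smooth $f$.*
2. *$YS_t=\int_0^t(Y\psi+\psi^2)\circ\phi_s\,ds-S_t\cdot\psi\circ\phi_t$.*
3. *If $\tau(u)$ is the return time to an integral curve of $Y$ with parameter $u$, then $S_{\tau(u)}=\tau'(u)$.*

*Proof.* We have $i_{[Y,X]}\omega=L_Y\eta-i_XL_Y\omega=-\psi\eta$, so $[X,Y]=\psi X$. Hence $D\phi_t(Y)=Y-S_tX$, which is (1). For (2), apply (1) to $\psi$ and integrate by parts in time. For (3), differentiate the return map, which is a translation in $u$. ∎

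**Lemma 2.2.** *Along a passage through a box at level $u\neq0$,*
$$\int\psi\,dt=-\frac cu+O(|u|^{-1/2}),\qquad \int|Y\psi+\psi^2|\,dt=O(u^{-2}),$$
*uniformly for regimes near $P$.*

*Proof.* Let $\sigma$ be the density of area in the box, so that $\sigma(0)=c$, and put $R^2=\xi^2+\zeta^2$. Then $Y=(\zeta,\xi)/R^2$, so
$$\psi=-4u/R^4+O(1/R),\qquad |Y\psi|+\psi^2=O(R^{-4}).$$
Parametrize the passage by $|\xi|=|u|^{1/2}e^{s}$, with $|s|\le\log(r|u|^{-1/2})$. Then $R^2=2|u|\cosh 2s$ and $dt=(c+O(R))\,|ds|$. Both estimates follow by integration, using $\int_{\mathbb R}\cosh^{-2}(2s)\,ds=1$. ∎

## 3. Edge regimes

We call $P$ an **edge regime** if the following hold.

1. The surface $\Sigma$ is connected, the image of $H_1(\Sigma)$ in $\Lambda$ has rank three, and the zeros of $X$ are four non-degenerate saddles $\pm s_1,\pm s_2$.
2. For $i=1,2$, the separatrices of $\pm s_i$ form a graph $\Gamma_i$ with a loop at each vertex and two edges joining the vertices. These two edges form a closed curve of class zero.
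3. Each component of $\Sigma\setminus(\Gamma_1\cup\Gamma_2)$ is a cylinder of closed orbits with one boundary on $\Gamma_1$ and the other on $\Gamma_2$.

In particular $\Sigma$ has genus three. The saddles $\pm s_i$ have the same weight, which we call $c_i$.

**The graphs.** At a saddle, each incoming separatrix continues into one outgoing separatrix on its upper side and into the other on its lower side. Since $\iota$ exchanges up and down, exactly one vertex $p=p_i$ of $\Gamma_i$ has a loop $e$ that continues into itself on the upper side. Let $a=a_i$ be the edge from $p$ to $-p$, and use primes for images under $\iota$. Nearby orbits then continue as follows.

| | above | below |
|---|---|---|
| at $p$ | $e\to e,\quad a'\to a$ | $e\to a,\quad a'\to e$ |
| at $p'$ | $e'\to a',\quad a\to e'$ | $e'\to e',\quad a\to a'$ |

So $\Gamma_i$ has two upper *faces*, $e$ and $e'a'a$, and two lower faces, $e'$ and $eaa'$. The two faces on each side have opposite classes.

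**The cylinders.** Let $C_+$ and $C_-$ be the cylinders with bottom on $\Gamma_1$ and top on $\Gamma_2$. Name them so that their widths, measured by $\eta$, satisfy $w_+\ge w_-$. The other two cylinders are $\iota C_\pm$. The orbits in $C_\pm$ have class $\pm\gamma$ for some $\gamma\in\Lambda$ with $B\cdot\gamma=0$, and every loop has class $\gamma$ or $-\gamma$.

We need two more classes. Let $\beta$ be the class of a closed curve that goes up across $C_+$, along $\Gamma_2$, down across $C_-$ and along $\Gamma_1$. Let $J$ be a path from $p_1$ to $p_2$ that crosses $C_+$ once and otherwise runs in the graphs. Let $\ell$ be the class of the closed curve made of $J$, $a_2$, the reverse of $\iota J$, and $a_1'$.

These two curves, the image of the first under $\iota$, and the cycles in the graphs generate $H_1(\Sigma)$. By the rank condition, $\gamma,\beta,\ell$ are linearly independent.

**Nearby regimes.** For $Q=(B,E)$ near $P$, define the analytic functions
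$$h_i(Q)=\int_{a_i}\eta_Q,\qquad \delta(Q)=-B\cdot\gamma .$$
They vanish at $P$. Since $a_ia_i'$ has class zero and $\iota$ reverses $\eta$,
$$\int_{a_i'}\eta_Q=-h_i,\qquad B\cdot\ell=2\int_J\eta_Q+h_2-h_1. \tag{3.1}$$

An orbit of $Q$ that passes a saddle at a small level $u$ obeys the table, with "above" meaning $u>0$. If $u=0$, it ends at the saddle. After following an edge, it reaches the next saddle at level $u-\int_{\rm edge}\eta_Q$. Similarly, away from the graphs, the return map to a transversal of $C_\pm$ is the translation by $\pm\delta(Q)$. In particular, if $h_1=h_2=\delta=0$ at $Q$, then the graphs and cylinders persist.

**Assumptions.** The edge regime $P$ is **admissible** if it satisfies the following.

- **(A1)** $\partial_E(h_1-h_2)\ne0$ at $P$. Thus $\mathcal S=\{h_1=h_2\}$ is locally a graph over the $B$-plane. If $h(B)$ denotes the common value of $h_1$ and $h_2$ on $\mathcal S$, then $dh$ and $d\delta$ are independent at $P$.
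- **(A2)** At $P$, the Hessian of $h$ is non-zero on the line $\ker d\delta$ and on the line $\ker d(h+\delta)$.
- **(A3)** $w_+\neq w_-$, and $\varrho(P)=w_+/(w_+-w_-)$ is not an integer.
- **(A4)** The ratio $c_1/c_2$ is not $1$, and is not $n/(n+1)$ or $(n+1)/n$ for any integer $n\ge1$.

**Remark 3.1.** Assumption (A1) allows us to make the perturbation of Section 4. Assumptions (A2) and (A3) control the widths of the new cylinders, and hence ergodicity. Assumption (A4) prevents the shears of successive reflections from cancelling. The ratios it excludes form a closed subset of $[1/2,2]$.

## 4. Picking the next regime

Fix an admissible edge regime $P$. By (A1), there is an analytic curve $P(d)$ through $P=P(0)$ on which
$$h_1=h_2=-d,\qquad \delta=d .$$
We take $d>0$ small. Orbits of $P(d)$ drift up in $C_+$ and down in $C_-$, by $d$ on each turn.

**Lemma 4.1.** *For the flow of $P(d)$ near $\Gamma_i$, the following hold.*

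1. *An orbit that drifts towards $\Gamma_i$ through a lower face, at levels not in $d\mathbb Z$, is reflected: it drifts away through the other lower face. Its levels are all congruent modulo $d$ and less than $d$. Each small number below $-d$ in this congruence class occurs exactly four times as a level, and there are four further passages. The symmetric statement holds for upper faces.*
2. *At levels in $d\mathbb Z$, the orbit drifting in through a lower face ends at $p'$, and the orbit drifting out through the other lower face begins at $p'$. These two separatrices bound an upper sector at $p'$. The symmetric statement holds for upper faces, with $p$ in place of $p'$.*
3. *The remaining separatrices form a saddle connection from $p'$ to $p$, and its image under $\iota$. Each follows two edges of $\Gamma_i$, and together they have class zero. As a function of the regime, the integral of $\eta$ along the first is $-h_i-\delta$.*

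*Proof.* Reversing time, and exchanging the names of $a$ and $a'$, preserves the table, $h_i$ and the statement, but changes the sign of the class of $e$. So we may assume that $e$ has class $\gamma$. Then $e$ and $a$ raise the level by $d$, while $e'$ and $a'$ lower it by $d$.

Record a passage by the edge of arrival and the level. The table gives
$$(e,u)\to(a,u+d)\to(a',u)\to(e,u+d)\qquad\text{if } u<-d,$$
$$(e,u)\to(a,u+d)\to(e',u)\to(e',u-d)\to\cdots\qquad\text{if } -d<u<0.$$
Each level below $-d$ is therefore met three times on the way in and once on the way out, and (1) follows.

Next, $(e,-d)\to(a,0)$ ends at $p'$, while the separatrix leaving $p'$ along $e'$ continues as $(e',-d)\to(e',-2d)\to\cdots$. The transition $a\to e'$ occurs above $p'$, which gives (2). The separatrix leaving $p'$ along $a'$ continues as $(a',-d)\to(e,0)$, which gives (3). The statements about upper faces follow by applying $\iota$. ∎

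**Closing the orbits.** At $P$ we have $B\cdot\beta=w_+-w_->0$, so $v=d/(B\cdot\beta)$ is a coordinate on the curve $P(d)$. For a large integer $k$, let $P_k=P(d_k)$ be the point with $v=1/k$. At this point $B\cdot\beta=kd_k$.

Let $W$ be the union of $C_+$, $C_-$ and thin neighbourhoods of the two graphs. At $P_k$, all periods of $\eta$ on $W$ lie in $d_k\mathbb Z$. So the *phase*
$$\Theta=\frac{H-H(p_1)}{d_k}\pmod 1$$
is well defined on $W$, and is constant along orbits in $W$. It equals $0$ at $\pm p_1$. By (3.1), at $\pm p_2$ it equals
$$\theta_k\equiv\frac{B\cdot\ell}{2d_k}\pmod 1,\qquad \theta_k\in[0,1). \tag{4.1}$$

**Lemma 4.2.** *There is an infinite set of $k$ along which the $\theta_k$ are distinct, lie in $(0,1)$ and converge to some $\theta\ne1/2$. If $\varrho(P)\notin\frac12\mathbb Z\cup\frac13\mathbb Z$, we can arrange that $\theta\in[1/4,3/4]$.*

*Proof.* Since $\gamma,\beta,\ell$ are independent, the functions
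$$v=-\frac{B\cdot\gamma}{B\cdot\beta},\qquad \varrho=\frac{B\cdot\ell}{2B\cdot\beta}$$
are projective coordinates on the $B$-plane near $P$. In these coordinates the curve $\{h+\delta=0\}$ is a graph $\varrho(v)$, with $\varrho(0)=\varrho(P)$. By (A2) this curve has non-zero curvature at $P$. That property is projectively invariant, so $\varrho''(0)\ne0$. Now (4.1) gives
$$\theta_k\equiv k\varrho(1/k)=k\varrho(P)+\varrho'(0)+\frac{\varrho''(0)}{2k}+O(k^{-2})\pmod 1 .$$

If $\varrho(P)$ is irrational, this sequence is equidistributed, and we take $\theta=1/3$. Otherwise $\varrho(P)$ has denominator $q\ge2$, by (A3). Along each residue class modulo $q$, the sequence converges modulo $1$ and is eventually strictly monotone. The $q$ limits are equally spaced, so one of them is not $1/2$. If $q\ge4$, at least two of them lie in $[1/4,3/4]$. ∎

From now on, $k$ belongs to this set.

**Proposition 4.3.** *For large $k$, the regime $P_k$ is an admissible edge regime, with the same surface $\mathcal S$, and $\varrho(P_k)\notin\frac12\mathbb Z\cup\frac13\mathbb Z$. Its cylinders are $Z$, $Z'$, $\iota Z$ and $\iota Z'$, where:*

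1. *each orbit in $Z\cup Z'$ goes once up $C_+$ and once down $C_-$ in a period, and has class $\beta+k\gamma$;*
2. *$Z$ has width $\theta_kd_k$, and its bottom is on the new graph $\Gamma_1$;*
3. *$Z'$ has width $(1-\theta_k)d_k$, and its bottom is on the new graph $\Gamma_2$.*

*Proof.* Take a transversal of width $d_k$ in the middle of $C_+$, with endpoints of phase $0$. A point on it with phase different from $0$ and $\theta_k$ drifts up and is reflected at $\Gamma_2$. It then drifts down $C_-$, is reflected at $\Gamma_1$, and returns with the same phase. So its orbit is closed. Its class has the form $\beta+j\gamma$ and is orthogonal to $B$, whence $j=k$.

By Lemma 4.1(1) and (2), the orbit of phase $0$ is a loop at $p_1$, and the orbit of phase $\theta_k$ is a loop at $p_2'$. These loops, their images under $\iota$, and the connections in Lemma 4.1(3) form two graphs of the required kind. The phase intervals $(0,\theta_k)$ and $(\theta_k,1)$ sweep out $Z$ and $Z'$. Together with their images under $\iota$, these cylinders account for all eight faces, so they fill $\Sigma$. Hence $P_k$ is an edge regime.

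By Lemma 4.1(2), the distinguished vertex of the new $\Gamma_i$ is $p_i'$. By Lemma 4.1(3), the new functions are
$$h_i^{\rm new}=-h_i-\delta,\qquad \delta^{\rm new}=\pm B\cdot(\beta+k\gamma).$$
Thus $\mathcal S$ is unchanged, and the Hessian of $h$ changes sign. As $k\to\infty$, both $\ker d\delta^{\rm new}$ and $\ker d(h^{\rm new}+\delta^{\rm new})$ tend to $\ker d\delta$. So (A1) and (A2) hold for large $k$. Assumption (A4) holds by continuity. Finally,
$$\varrho(P_k)=\frac12+\frac1{2|2\theta_k-1|}$$
converges through eventually distinct values, so it eventually avoids the discrete set $\frac12\mathbb Z\cup\frac13\mathbb Z$. ∎

## 5. Shearing

For smooth functions $f,g$ on $\mathbb T^3$ and a regime $Q$, put
$$D_Q(t;f,g)=\int (Xf)\circ\phi_t\cdot g\,d\mu .$$
This is continuous in $(Q,t)$. The point of the next result is that $T$ does not depend on $k$.

**Theorem 5.1.** *For all $f,g$ and $\nu>0$, there are $T$ and $k_0$ such that $|D_{P_k}(t;f,g)|<\nu$ whenever $k\ge k_0$ and $t\ge T$.*

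*Proof.* It suffices to show that $D_{P_k}(t;f,g)\to0$ along any sequence on which $k\to\infty$ and $t\to\infty$. We may pass to subsequences. Write $d=d_k$.

**Localization.** Let $\chi_0$ be a smooth cutoff that is invariant under the flow of $P$, is compactly supported in the four open cylinders of $P$, and equals $1$ on most of $\Sigma$. Since $X_P(\chi_0f)=\chi_0X_Pf$, replacing $f,g$ by $\chi_0f,\chi_0g$ changes $D_{P_k}$ by a small amount for large $k$, uniformly in $t$.

So we may assume that $f$ and $g$ are fixed functions on $\Sigma$, supported in the interior of a set $K$ made of one closed subcylinder in each cylinder of $P$. Shrink the boxes so that they miss a neighbourhood of $K$. Implied constants may depend on these choices and on the cutoff parameters below, but not on $k$ or $t$.

Let $O$ be the open set of points $p$ with $p,\phi_tp\in\operatorname{int}K$. For $p\in O$, let $m(p)$ be the number of reflections of its orbit up to time $t$. This is the number of times the orbit moves from one component of $K$ to another, and it is locally constant on $O$. Put $O_0=\{m=0\}$ and $O_1=\{m\ge1\}$.

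Let $\chi$ be smooth on $O_j$, with $0\le\chi\le1$ and $S_t\neq0$ on its support. The function $(f\circ\phi_t)g$ has compact support in $O$. So Lemma 2.1(1) and the divergence theorem give
$$\int_{O_j}(Xf)\circ\phi_t\cdot g\chi\,d\mu=\int_{O_j}\Big[(Yf)\circ\phi_t\cdot\frac{g\chi}{S_t}+f\circ\phi_t\cdot(Y+\psi)\Big(\frac{g\chi}{S_t}\Big)\Big]d\mu .$$
The right side is bounded by a constant times
$$\sup_{O_j\cap\,\operatorname{supp}\chi}\left(\frac{1+|Y\chi|}{|S_t|}+\frac{|YS_t|}{S_t^2}\right). \tag{5.1}$$
For each $j$, we will find cutoffs $\chi$ that equal $1$ off a set of arbitrarily small area and for which (5.1) tends to zero. This will prove the theorem.

**Orbits with no reflection.** Such an orbit stays in a compact part of one cylinder $C$ of $P$. Suppose that the drift in $C$ is upward; the other case is symmetric. Let $u\in(0,w)$ be the height in $C$, and let $\tau(u)$ be the period for $P$. The function $\tau$ is analytic and integrable, and tends to infinity at both ends.

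The return times of $P_k$ to an integral curve of $Y$ converge to $\tau$ in $C^1$ on compact intervals. Up to bounded errors, $t$ is the sum of these return times over a progression with difference $d$. By Lemma 2.1(3), $S_t$ is the sum of their derivatives, again up to bounded errors. Hence, if $p\in O_0$ has height $u$ and $\phi_tp$ has height $u'$, then uniformly in $p$
$$td=\int_u^{u'}\tau+o(1),\qquad \frac{S_t(p)}t=\frac{\langle\tau'\rangle}{\langle\tau\rangle}+o(1). \tag{5.2}$$
Here $\langle\cdot\rangle$ is the average over the interval between $u$ and $u'$.

We may assume that $td\to s\in[0,\infty]$. If $s\ge\int_0^w\tau$, then $O_0\cap C$ is eventually empty. Otherwise, define $\Phi(u)$ by $\int_u^{\Phi(u)}\tau=s$. This function is analytic on an interval $(0,u_*)$.

We claim that the average of $\tau'$ between $u$ and $\Phi(u)$ vanishes only for isolated $u$. If $s=0$, this holds because $\tau$ is not constant. If $s>0$, it holds because the analytic function $\tau\circ\Phi-\tau$ tends to $-\infty$ as $u\to0$.

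Only finitely many of these zeros have both $u$ and $\Phi(u)$ among the heights of $K$. Let $\chi$ be a fixed function of the height that vanishes near them. By (5.2) and compactness, $|S_t|/t$ is eventually bounded below on $O_0\cap\operatorname{supp}\chi$. Also $Y\chi=O(1)$, and $YS_t=O(t)$ by Lemma 2.1(2). So (5.1) is $O(1/t)$.

**Orbits with reflections.** We treat points of $C_+\cup C_-$; the other two cylinders are symmetric. Fix a small $\nu_0>0$. Let $\chi$ be a function of the phase that vanishes within $\nu_0$ of $0$ and $\theta_k$, and equals $1$ at distance more than $2\nu_0$ from them. The part of $K$ where $\chi\ne1$ has area at most a fixed multiple of $\nu_0$. We can take $Y\chi=O(1/d)$.

Let $p\in O_1\cap\operatorname{supp}\chi$. Its orbit is reflected $m_1$ times at $\Gamma_1$, always from above, and $m_2$ times at $\Gamma_2$, always from below. Here $m_1+m_2=m\ge1$ and $|m_1-m_2|\le1$. Every passage has level $|u|\ge\nu_0d$.

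By Lemma 4.1(1), the passages through the boxes during one reflection at $\Gamma_2$ satisfy
$$\sum-\frac1u=\frac4d\Big(\log\frac1d+O(1)\Big),\qquad\sum|u|^{-1/2}=O(1/d),\qquad\sum u^{-2}=O(1/d^2).$$
At $\Gamma_1$ the same holds, with the opposite sign in the first sum. The orbit makes $O(m/d)$ turns, so it spends time $O(m/d)$ outside the boxes. Lemmas 2.2 and 2.1(2) now give
$$S_t=\frac4d\Big((m_2c_2-m_1c_1)\log\frac1d+O(m)\Big),\qquad YS_t=O\big(m/d^2+|S_t|\big),$$
where the weights are those of $P_k$.

For the weights of $P$, assumption (A4) says that none of the numbers $|m_2c_2-m_1c_1|/m$ is zero. They tend to $|c_2-c_1|/2>0$ as $m\to\infty$, so they are bounded below. The same is then true for $P_k$, uniformly for large $k$. Therefore $|S_t|$ is at least a constant times $(m/d)\log(1/d)$, and (5.1) is $O(1/\log(1/d))$. ∎

## 6. Ergodicity

Let $f$ be a real continuous function on $\mathbb T^3$. For a regime $Q$, let $\Pi$ be the projection onto the invariant functions in $L^2(\mu)$, and put $A_Tf=\frac1T\int_0^Tf\circ\phi_s\,ds$. By the mean ergodic theorem,
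$$V(Q,f):=\|\Pi f\|^2-\Big(\int f\,d\mu\Big)^2=\inf_{T>0}\Big\|A_Tf-\int f\,d\mu\Big\|^2 .$$
Thus $V(\cdot,f)$ is upper semicontinuous. The flow is ergodic if $V(Q,f)=0$ for a dense set of $f$.

For an edge regime $P$, put $U=C_+\cup C_-$, which has measure $1/2$, and define the imbalance
$$I(P,f)=\int_Uf\,d\mu-\int_{\iota U}f\,d\mu .$$

**Lemma 6.1.** *As $k\to\infty$,*
$$\limsup V(P_k,f)\le I(P,f)^2,\qquad I(P_k,f)\to(2\theta-1)\,I(P,f).$$

*Proof.* By approximation in $L^2$, we may work with a function $f$ on $\Sigma$ that is compactly supported in the open cylinders of $P$. Write $d=d_k$.

An orbit in $Z\cup Z'$ crosses $C_+$ and $C_-$ once each, at heights spaced by $d$. So the integral of $f$ over one period is a Riemann sum, and uniformly over these orbits
$$d\oint f\,dt=\int_Uf\,\omega+o(1). \tag{6.1}$$
Applying this to cutoffs shows that every period is at least $(\omega(U)-o(1))/d$. The same statements hold in $\iota Z\cup\iota Z'$, with $\iota U$ in place of $U$.

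On a cylinder of closed orbits, the integral of $(\Pi f)^2\omega$ is the integral of $(\oint f\,dt)^2/\text{period}$ over the heights. The total width of $Z$ and $Z'$ is $d$. Hence
$$\limsup\|\Pi f\|^2\le2\Big(\int_Uf\,d\mu\Big)^2+2\Big(\int_{\iota U}f\,d\mu\Big)^2=\Big(\int f\,d\mu\Big)^2+I(P,f)^2 .$$

The set $U$ for the regime $P_k$ is $Z\cup\iota Z'$. By (6.1) and Proposition 4.3, the integral of $f$ over it tends to $\theta\int_Uf\,d\mu+(1-\theta)\int_{\iota U}f\,d\mu$. The same holds for its complement, with $U$ and $\iota U$ exchanged. Subtracting gives the second claim. ∎

## 7. Mixing of the limit flow

*Proof of Theorem 1.3.* By Proposition 4.3, the given neighbourhood contains an admissible edge regime $Q_1$ with $\varrho(Q_1)\notin\frac12\mathbb Z\cup\frac13\mathbb Z$. Let $\mathcal B_1\subset\mathcal S$ be a small closed disc centred at $Q_1$.

Enumerate the real trigonometric polynomials with rational coefficients as $f_1,f_2,\dots$, and the non-zero vectors of $\Lambda$ as $\lambda_1,\lambda_2,\dots$. Let $L(Q)$ be the infimum of the lengths of the saddle connections of $Q$. This function is lower semicontinuous, because compact initial arcs of separatrices vary continuously.

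Suppose that $Q_n$ and a disc $\mathcal B_n$ centred at it have been chosen. Apply Sections 4–6 to $P=Q_n$, with $\theta\in[1/4,3/4]$. Theorem 5.1 provides a time $T_n\ge n$, which we may take larger than $T_{n-1}$. For all large $k$, the regime $Q=P_k$ lies in the interior of $\mathcal B_n$ and satisfies the following, for all $i,j\le n$.

1. $|D_Q(t;f_i,f_j)|<1/n$ for all $t\ge T_n$.
2. $V(Q,f_i)<I(Q_n,f_i)^2+1/n$.
3. $|I(Q,f_i)|<\frac12|I(Q_n,f_i)|+1/n$.
4. $L(Q)>\frac32L(Q_n)$.
5. $B\cdot\lambda_n\ne0$.

Here (2) and (3) are Lemma 6.1. For (4), the new loops have class $\pm(\beta+k\gamma)$ and so are very long, while each of the other new connections follows two old ones. For (5), the curve $\{h+\delta=0\}$ is analytic and is not a line, so it meets any line in isolated points.

Let $Q_{n+1}$ be such a regime. It determines $T_{n+1}$. Now choose a closed disc $\mathcal B_{n+1}\subset\mathcal B_n$ centred at $Q_{n+1}$, of radius less than $1/n$, on which (2), (4) and (5) hold, and on which (1) holds for $t\in[T_n,T_{n+1}]$. This is possible by continuity and semicontinuity.

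Let $Q$ be the point of $\bigcap\mathcal B_n$. It has four non-degenerate saddles. By (4) it has no saddle connections, and by (5) the coordinates of $B$ are rationally independent. By (3), $I(Q_n,f_i)\to0$ for each $i$. So $V(Q,f_i)=0$ by (2), and the flow is ergodic.

The intervals $[T_n,T_{n+1}]$ cover a half-line. Hence (1) gives $D_Q(t;f,g)\to0$ as $t\to\infty$, for $f,g$ in our list. For fixed $s$, it follows that
$$\int(f\circ\phi_s-f)\circ\phi_t\cdot g\,d\mu=\int_0^sD_Q(t+s';f,g)\,ds'\to0 .$$
Averaging over $s\in[0,T]$ gives $\int(A_Tf-f)\circ\phi_t\cdot g\,d\mu\to0$ for every $T$. By ergodicity, $A_Tf\to\int f\,d\mu$ in $L^2$ as $T\to\infty$. Therefore
$$\int f\circ\phi_t\cdot g\,d\mu\to\int f\,d\mu\int g\,d\mu .$$
Our functions are dense in $L^2(\mu)$, so the flow is mixing.

At each stage we may use two different values of $k$, with disjoint discs. This produces a Cantor set in $\mathcal S$, and $\mathcal S$ is a graph over the $B$-plane. ∎

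## 8. The tight-binding surface

Put $\varepsilon_0=\cos x+\cos y+\cos z$ and $\Sigma_0=\{\varepsilon_0=0\}$. We consider laws $\varepsilon=\varphi\,\varepsilon_0$, where $\varphi$ is positive, even and analytic. On $\Sigma_0$, the factor $\varphi$ changes the speed but not the trajectories. We take $E=0$ and $B=(b,0,1)$, so that $H=bx+z$.

**A planar picture.** Let $F=\cos x+\cos z$. Then $\Sigma_0$ is the double of the region $\{|F|\le1\}$ of the $(x,z)$-torus along its boundary. This region is the complement of the interiors of two discs. The disc $\Delta=\{F\ge1\}$ lies in $[-\pi/2,\pi/2]^2$, and $y=\pi$ over its boundary. The other disc is $\Delta+(\pi,\pi)$, and $y=0$ over its boundary.

The boundary of $\Delta$ has positive curvature, because on it
$$\cos x\sin^2z+\cos z\sin^2x=1-\cos x\cos z>0 .$$
Trajectories are doubles of the chords of slope $-b$ that run between the discs. The fixed points are the four points at which such a chord is tangent to a disc.

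Choose $b>0$ so that the line of slope $-b$ through $(\pi,0)$ is tangent to $\Delta$, at a point $(x_0,z_0)$. Then $0<x_0,z_0<\pi/2$.

**Lemma 8.1.** *We have $7/13<b<5/9$.*

*Proof.* The line of slope $-7/13$ through $(\pi,0)$ enters the interior of $\Delta$. Indeed, at $x=\pi/6$ it has $F=\sqrt3/2+\sin(2\pi/39)>1$.

The line of slope $-5/9$ meets the square $[-\pi/2,\pi/2]^2$ where $\pi/10\le x\le\pi/2$. There
$$\cos z=\sin\Big(\frac{5x}9-\frac\pi{18}\Big)\le\frac{5x}9-\frac\pi{18}<1-\cos x .$$
For $x\le1$, the last inequality follows from $1-\cos x\ge11x^2/24$, since the resulting quadratic has discriminant $25/81-11\pi/108<0$. It persists for $1\le x\le\pi/2$ because $\sin x>5/9$ there. So this line misses $\Delta$. ∎

Put $s_1=(x_0,\pi,z_0)$ and $s_2=s_1+(\pi,\pi,\pi)$.

**Proposition 8.2.** *The regime $P=((b,0,1),0)$ is an edge regime for $\varphi\,\varepsilon_0$. It satisfies (A1), (A2) and (A3), the surface $\mathcal S$ is $\{E=0\}$, and $c_1/c_2=\varphi(s_2)/\varphi(s_1)$.*

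*Proof.* **Saddles.** The fixed points are $\pm s_1,\pm s_2$. In the basis $(1,0,-b)$, $(0,1,0)$ of $B^\perp$, the Hessian of $\varepsilon_0$ at $s_1$ is $\operatorname{diag}(-A,1)$, where
$$A=\cos x_0+b^2\cos z_0\in(0,1).$$
So $s_1$ is a non-degenerate saddle. Translation by $(\pi,\pi,\pi)$ changes the sign of $\varepsilon_0$ and preserves $\Sigma_0$ and $\eta$. Hence $s_2$ is also a non-degenerate saddle, and it has the same weight as $s_1$ when $\varphi=1$. This gives the formula for $c_1/c_2$.

**Graphs and cylinders.** Lift the picture to the plane. The discs form horizontal rows, lying in consecutive strips of height $\pi$, with the two types of disc alternating from row to row.

The line through $(\pi,0)$ is tangent to both $\Delta$ and $\Delta+(2\pi,0)$. So the images under $H$ of the discs in any one row are intervals of length $2\pi b$ that tile $\mathbb R$. Thus a line of slope $-b$ either crosses exactly one disc of a given row, or is tangent to two consecutive ones.

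Between the rows at $z=0$ and $z=\pi$, the chords are parametrized by $H$ modulo $2\pi b$. The singular chords are at $H\equiv\pi b$ and $H\equiv\pi$, and these are distinct by Lemma 8.1. The remaining chords form two cylinders, each joining a singular level of one type to a singular level of the other. Their widths are $\pi(3b-1)$ and $\pi(1-b)$. Their images under $\iota$ are the other two cylinders.

A common tangent segment doubles to two edges that together have class zero. Its continuations to the neighbouring rows double to two loops, of class $\pm(0,2\pi,0)$. The lines $x\pm z=\pi$, on which $F=0$, lift to closed curves of class $2\pi(1,0,\mp1)$. So the rank is three, and $P$ is an edge regime with $\gamma=\pm(0,2\pi,0)$.

By Lemma 8.1, $\varrho(P)=(3b-1)/(4b-2)$ lies strictly between $3$ and $4$. This is (A3).

**Derivatives.** Let $s_i(B,E)$ be the continuations of the saddles. The translation symmetry shows that $h_1=h_2$ whenever $E=0$. More precisely, with one common sign,
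$$h_1=\pm B\cdot\big(2s_1-(2\pi,2\pi,0)\big),\qquad h_2=\pm B\cdot\big(2s_2-(4\pi,4\pi,2\pi)\big).$$
Write $\nabla\varepsilon(s_i)=\kappa_iB$. Then $\partial_E(B\cdot s_i)=1/\kappa_i$, and $\kappa_1<0<\kappa_2$. So $\partial_E(h_1-h_2)\ne0$ and $\mathcal S=\{E=0\}$.

On $\mathcal S$ we may compute with $\varepsilon_0$, and there $B\cdot ds_1=0$. Hence at $P$
$$dh=\mp2(\pi-x_0)\,dB_1,$$
while $d\delta$ is $2\pi\,dB_2$ up to sign. This gives (A1).

Now differentiate the relation $\nabla\varepsilon_0(s_1)=-\kappa B$, in which $\kappa=\sin z_0$ at $P$, and pair with the above basis of $B^\perp$. We get
$$ds_1=\frac{\kappa\,dB_1}{A}\,(1,0,-b)-\kappa\,dB_2\,(0,1,0).$$
Therefore
$$\operatorname{Hess}h=\pm2\,ds_1\cdot dB=\pm2\kappa\Big(\frac{dB_1^2}{A}-dB_2^2\Big).$$
On $\ker d\delta$ we have $dB_2=0$. On $\ker d(h+\delta)$ we have $|dB_2|=(1-x_0/\pi)|dB_1|$. Since $A<1$, the Hessian is non-zero on both lines. This is (A2). ∎

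*Proof of Theorem 1.1.* For $\varphi=2+\cos y$, Proposition 8.2 gives $c_1/c_2=3$, so $P$ is admissible. Apply Theorem 1.3. The resulting regimes lie on $\mathcal S$, so they all have $E=0$. ∎

*Proof of Theorem 1.2.* Take $\varphi=1$ in Proposition 8.2. By (A1), the functions $h_1,h_2,\delta$ are local coordinates at $P$. They depend continuously, in $C^2$, on the law in $C^3$. So every even analytic law $\varepsilon$ that is $C^3$-close to $\varepsilon_0$ has a unique regime $(B,E)$ near $P$ at which all three vanish, and this regime depends continuously on $\varepsilon$. As noted in Section 3, the graphs and cylinders persist, so it is an edge regime. It satisfies the open conditions (A1), (A2) and (A3).

Condition (A4) is open as well. To see that it is dense, replace $\varepsilon$ by $\varepsilon+\nu(\varepsilon-E)\cos y$ for small $\nu$. This keeps the Fermi surface and the edge regime, and multiplies the speed by $1+\nu\cos y$. Since $\cos y$ is close to $-1$ at $s_1$ and close to $1$ at $s_2$, the ratio $c_1/c_2$ is strictly monotone in $\nu$. So (A4) holds for all but countably many small $\nu$. Theorem 1.3 now applies on an open dense set of laws. ∎

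## References

[Arn] V. I. Arnold, *Topological and ergodic properties of closed 1-forms with incommensurable periods*, Funct. Anal. Appl. 25 (1991).

[AHS] A. Avila, P. Hubert, A. Skripchenko, *Diffusion for chaotic plane sections of 3-periodic surfaces*, Invent. Math. 206 (2016).

[CW] J. Chaika, A. Wright, *A smooth mixing flow on a surface with nondegenerate fixed points*, J. Amer. Math. Soc. 32 (2019).

[D1] I. A. Dynnikov, *Semiclassical motion of the electron. A proof of the Novikov conjecture in general position and counterexamples*, Amer. Math. Soc. Transl. Ser. 2, 179 (1997).

[D2] I. A. Dynnikov, *The geometry of stability regions in Novikov's problem on the semiclassical motion of an electron*, Russian Math. Surveys 54 (1999).

[DHS] I. Dynnikov, P. Hubert, A. Skripchenko, *Dynamical systems around the Rauzy gasket and their ergodic properties*, arXiv:2011.15043.

[DMN] I. A. Dynnikov, A. Ya. Maltsev, S. P. Novikov, *Geometry of quasiperiodic functions on the plane*, Russian Math. Surveys 77 (2022).

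[FKZ] B. Fayad, A. Kanigowski, R. Zelada, *A non-mixing Arnold flow on a surface*, arXiv:2308.01247.

[FU] G. Forni, C. Ulcigrai, *Time-changes of horocycle flows*, J. Mod. Dyn. 6 (2012).

[KOZ] A. Kanigowski, A. Okunev, R. Zelada, *Weak mixing for area preserving flows on surfaces*, arXiv:2602.15719.

[KSS] A. B. Katok, Ya. G. Sinai, A. M. Stepin, *Theory of dynamical systems and general transformation groups with invariant measure*, J. Soviet Math. 7 (1977); Russian original 1975.

[Koc] A. V. Kochergin, *Mixing in special flows over a shifting of segments and in smooth flows on surfaces*, Mat. Sb. 96 (1975).

[Nov] S. P. Novikov, *The Hamiltonian formalism and a multivalued analogue of Morse theory*, Russian Math. Surveys 37 (1982).

[Rav] D. Ravotti, *Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces*, Ann. Henri Poincaré 18 (2017).

[SK] Ya. G. Sinai, K. M. Khanin, *Mixing for some classes of special flows over rotations of the circle*, Funct. Anal. Appl. 26 (1992).

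[U1] C. Ulcigrai, *Mixing of asymmetric logarithmic suspension flows over interval exchange transformations*, Ergodic Theory Dynam. Systems 27 (2007).

[U2] C. Ulcigrai, *Absence of mixing in area-preserving flows on surfaces*, Ann. of Math. 173 (2011).

[Vee] W. A. Veech, *Strict ergodicity in zero dimensional dynamical systems and the Kronecker–Weyl theorem mod 2*, Trans. Amer. Math. Soc. 140 (1969).

[Zor] A. V. Zorich, *A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field*, Russian Math. Surveys 39 (1984).
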